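\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[hmargin=3cm,vmargin=3.4cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\capacity}{\operatorname{Cap}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}
\title{Chebyshev polynomials on an arbitrary Jordan arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which Jordan arcs have Widom factors converging to the constant predicted by Christiansen, Simon and Zinchenko, and we give sharp bounds for all other arcs. The predicted constant is a lower bound for every limit point, and it is exceeded by at most a factor $\Lambda^\tau$. Here $\tau$ is the harmonic measure of the part of the arc where the Green function fails to straighten under magnification, and $\Lambda$ is the supremum of all Widom factors of all continua. The prediction is correct if and only if $\tau=0$. We also prove that $4.06<\Lambda\le4\sqrt e$.
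\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\C$ be a continuum, that is, a compact connected set with more than one point. Its $n$th \emph{Chebyshev polynomial} $T_n$ is the monic polynomial of degree $n$ with the least supremum norm on $K$, and
\[
\W_n(K)=\frac{\|T_n\|_K}{\capacity(K)^n}
\]
is its $n$th \emph{Widom factor}. Szeg\H{o}'s inequality says that $\W_n\ge1$, and Faber showed that $\W_n\to1$ on analytic Jordan curves.

For a smooth Jordan arc $\gamma$, Widom \cite{Wid} expected the limit to be $2$. Circular arcs show otherwise \cite{TD,TY}. Christiansen, Simon and Zinchenko \cite[Conjecture~3.4]{CSZ} proposed the corrected formula
\begin{equation}\label{CSZ}
\lim_{n\to\infty}\W_n(\gamma)=1/\rho(\infty),
\end{equation}
where the outer function $\rho$, defined below, records how harmonic measure is shared between the two sides of $\gamma$. Alpan \cite{Alp} obtained an upper bound in this direction. Buchecker, Eichinger, Rubin and Wennman \cite{BERW} then proved \eqref{CSZ} for analytic arcs, and the corresponding upper bound for arcs of class $C^{2+\alpha}$. For rough sets, Andrievskii \cite{And} proved that $\W_n=O(1)$ on quasiconformal arcs and that $\W_n=O(\log n)$ on all continua.

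Both sides of \eqref{CSZ} make sense without any regularity, and from now on $\gamma$ is an arbitrary Jordan arc. Let $\phi$ be the conformal map of $\Omega=\widehat\C\setminus\gamma$ onto $\Delta=\{|w|>1\}\cup\{\infty\}$ with $\phi(\infty)=\infty$ and $\phi'(\infty)>0$. Let $G=\log|\phi|$ be the Green function, extended by zero to $\gamma$. The inverse $\psi=\phi^{-1}$ extends continuously to the unit circle $\T$, which splits into two arcs $\T_\pm$, each mapped homeomorphically onto $\gamma$. We write $w^*$ for the other preimage of $\psi(w)$.

Let $m$ be normalized arc length on $\T$. Harmonic measure is $\omega=\psi_*m=\omega_++\omega_-$, where $\omega_\pm=\psi_*(m|_{\T_\pm})$. Put
\[
p(w)=\frac{d\omega_\pm}{d\omega}(\psi(w)),\qquad w\in\T_\pm,
\]
with Borel versions chosen so that $p\ge0$ and $p(w)+p(w^*)=1$. Then $p>0$ a.e.\ and $\int\log p\,dm\ge-\log2$. We let $\rho$ be the outer function on $\Delta$ with modulus $p$ on $\T$ and $\rho(\infty)>0$. For a smooth arc, $\rho\circ\phi$ is the function used in \cite{BERW}.

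The validity of \eqref{CSZ} is decided by the magnifications of $G$. For $t>0$ and $w\in\T$, set
\[
A_{t,w}(\zeta)=\psi(e^tw)+(\zeta-1)\,te^tw\,\psi'(e^tw),\qquad u_{t,w}=t^{-1}\,G\circ A_{t,w}.
\]
At an interior point of a smooth arc, $u_{t,w}$ tends to $\ell_{p(w)}$ as $t\to0$, where
\[
\ell_p(\zeta)=\max\Big\{\Re\zeta,\;-\frac{1-p}{p}\Re\zeta\Big\}.
\]
We say that $G$ \emph{straightens} on a Borel set $E\subset\T$ if, for every $R>0$,
\[
\max_{|\zeta|\le R}|u_{t,w}(\zeta)-\ell_{p(w)}(\zeta)|\longrightarrow0\quad\text{in measure on $E$ as }t\to0.
\]
This property is preserved by countable unions, so we may define
\[
\tau(\gamma)=1-\max\{m(E):G\text{ straightens on }E\}.
\]
Finally, let $\Lambda$ be the supremum of $\W_n(K)$ over all $n\ge1$ and all continua $K$.

\begin{thm}\label{main}
For every Jordan arc $\gamma$,
\begin{equation}\label{bounds}
\frac1{\rho(\infty)}\le\liminf_{n\to\infty}\W_n(\gamma)\le\limsup_{n\to\infty}\W_n(\gamma)\le\frac{\Lambda^{\tau(\gamma)}}{\rho(\infty)}.
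\end{equation}
The formula \eqref{CSZ} holds if and only if $\tau(\gamma)=0$. In that case,
\begin{equation}\label{SW}
T_n(z)=\capacity(\gamma)^n\phi(z)^n\Big(\frac{\rho(\phi(z))}{\rho(\infty)}+o(1)\Big)
\end{equation}
locally uniformly in $\Omega$.
\end{thm}

By Lemma~\ref{cone}, $G$ straightens on the set where $\psi'$ has a finite non-zero angular limit. Hence $\tau(\gamma)$ is at most the harmonic measure of the twist points. In particular, $\tau=0$ for rectifiable arcs, which covers the conjecture as originally posed.

The von Koch arc, in contrast, has $\tau=1$ and violates \eqref{CSZ}. Indeed, straightening forces the magnified arcs to accumulate on a whole line, which is impossible for a quasiconformal arc without almost straight subarcs.

The bounds \eqref{bounds} are optimal for every value of $\tau$.

\begin{thm}\label{sharp}
For every $\alpha\in[0,1]$ there is a Jordan arc with $\tau(\gamma)=\alpha$ such that the limit points of $\W_n(\gamma)$ fill the interval $[1/\rho(\infty),\Lambda^\alpha/\rho(\infty)]$. Among injective continuous maps $[0,1]\to\C$ with the uniform topology, a residual set parametrizes arcs with $\rho\equiv1$, $\tau=1$ and limit set $[1,\Lambda]$.
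\end{thm}

The star $\{z:z^k\in[0,4]\}$ has $T_{k-1}=z^{k-1}$ and $\W_{k-1}=4^{1-1/k}$; see \cite{CER} for more on stars. This suggests that $\Lambda=4$, which turns out to be false.

\begin{thm}\label{const}
We have $4.06<\Lambda\le4\sqrt e<6.6$.
\end{thm}

In particular, no continuum has unbounded Widom factors. This question goes back to Pommerenke and is discussed in \cite{And} and \cite[Section~3]{CSZ}.

\subsection{Outline of the proofs}
In \cite{BERW}, trial polynomials give the upper bound and extremal signatures give the lower bound. We exchange these roles. For the upper bound we estimate the Cauchy transform of the exact extremal signature on a Green curve. The kernels that arise are those of \cite{And}, and Lemma~\ref{crowd} controls them with no assumption on the arc. Where $G$ straightens, derivatives of high order give the exact constant. Elsewhere, we build a new continuum from many copies of a short subarc and test against its Chebyshev polynomials. This produces the factor $\Lambda^\tau$.

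The lower bound rests on a weak-limit form of Visser's inequality for the extreme coefficients of a polynomial \cite{Vis}. It leads to the extremal problem solved in \cite[Section~3]{BERW}. The necessity of $\tau=0$ is a rigidity statement, which we prove by blow-up arguments in the spirit of \cite{KPT}. The bound $4\sqrt e$ comes from the flat metric defined by the Cauchy transform of the signature, in which balls have linear area growth (Lemma~\ref{area}).

\subsection{Discussion}
We have not determined the exact value of $\Lambda$, and there is no reason to think that our example is extremal. When $\tau>0$, we do not decide for which arcs the Widom factors converge to some larger limit. Our compactness arguments give no rates, so they do not replace the error terms obtained in \cite{BERW} for analytic arcs.

\section{The Green function at small scales}

We normalize so that $\capacity(\gamma)=1$. Discs $B(z,r)$ are closed, and constants $C,c>0$ are absolute unless a dependence is indicated. Put $\delta=G/|\nabla G|$. When $t$ is understood, we write
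\[
z_w=\psi(e^tw),\qquad\delta_w=\delta(z_w)=te^t|\psi'(e^tw)|.
\]
By Koebe's theorems, on $\{0<G\le4\}$ the function $\delta$ is comparable both to the distance to $\gamma$ and to the conformal radius of $\Omega$. On the same set, $\log\delta(z)$ and $\log|z-\xi|$, for $\xi\in\gamma$, are uniformly Lipschitz in the metric $|dz|/\delta=|d\log\phi|/G$. We call this the \emph{distortion property}. As $t\to0$, we have $\delta_w\to0$ and $z_w\to\psi(w)$ uniformly on $\T$.

For $X\subset\T$ and $t\le2$, the set $\{\psi(e^sw):w\in X,\ t<s<2t\}$ has area comparable to $t^{-1}\int_X\delta_w^2\,dm$. If $|z_w-\xi|\le R$ on $X$, this set lies in $B(\xi,CR)$. Hence
\begin{equation}\label{pack}
\int_{\{|z_w-\xi|\le R\}}\delta_w^2\,dm\le CtR^2,\qquad\xi\in\gamma.
\end{equation}

\begin{lem}\label{growth}
For $\xi\in\gamma$ and $0<r\le R\le R_0$,
\[
\omega(B(\xi,r))\le C\sqrt{r/R}\;\omega(B(\xi,R)),\qquad\max_{B(\xi,R)}G\le C\,\omega(B(\xi,2R)),
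\]
where $C$ depends only on $R_0$.
\end{lem}

\begin{proof}
Let $M(r)$ and $N(r)$ be the maximum and the mean of $G$ on $\partial B(\xi,r)$. Then $N(r)\le M(r)\le3N(2r)$ and $N(r)=\int_0^r\omega(B(\xi,s))\,ds/s$. Since $\operatorname{diam}\gamma\ge2$, Beurling's projection theorem gives $M(r)\le C\sqrt{r/R}\,M(R)$. The same estimate therefore holds for $N$. Choosing $a$ so that $N(aR)\le N(R)/2$, we get $N(R)\le2\log(1/a)\,\omega(B(\xi,R))$. Both claims follow, because $\omega(B(\xi,r))\le N(er)$.
\end{proof}

Below, $R_0$ is always an absolute constant. Distant parts of $\T$ may be mapped close to $z_w$, and we measure this crowding by
\[
\lambda_t(w)=\max_{L\ge1}\frac{\omega(B(z_w,L\delta_w))}{tL^3}.
\]

\begin{lem}\label{crowd}
Let $0<t\le2$.

\noindent{\rm(a)} We have $\int\lambda_t^{1/2}dm\le C$. For continuous $h\ge0$ on $\gamma$,
\[
\limsup_{t\to0}\int h(\psi)\,\lambda_t^{1/2}\,dm\le C\int h\,d\omega.
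\]
{\rm(b)} If $(1+|\zeta|)\delta_w\le1$, then $u_{t,w}(\zeta)\le C\lambda_t(w)(1+|\zeta|)^3$.

\noindent{\rm(c)} For $\xi\in\gamma$ and $L\ge1$,
\[
\int_{\{|z_w-\xi|\le L\delta_w\}}\frac{dm}{\lambda_t}\le CtL^5.
\]
\end{lem}

\begin{proof}
(a) Let $L_w$ be the least maximizer in the definition of $\lambda_t(w)$, and put $R_w=L_w\delta_w$ and $B_w=B(z_w,R_w)$. The radii $R_w$ are bounded by an absolute constant. For dyadic $\lambda,L\ge1$, let $X$ be the set where $\lambda\le\lambda_t<2\lambda$ and $L\le L_w<2L$.

If $w\in X$ and $\xi\in B_w\cap\gamma$, then $B_w\subset B(\xi,2R_w)\subset B(z_w,3R_w)$, so that $\omega(B(\xi,2R_w))\asymp\lambda tL^3$. For fixed $\xi$, Lemma~\ref{growth} shows that all these radii $R_w$ are comparable. By \eqref{pack},
\[
m\{w\in X:\xi\in B_w\}\le CtL^2.
\]
Integrating against $\omega$ and using $\omega(B_w)\ge\lambda tL^3$ gives $m(X)\le C/(\lambda L)$. For fixed $L$, the discs $B_w$ shrink uniformly to $\psi(w)$ as $t\to0$. Integrating against $h\,d\omega$ therefore gives $\int_Xh(\psi)\,dm\le C(\lambda L)^{-1}\int h\,d\omega+o(1)$. We multiply these two bounds by $\lambda^{1/2}$ and sum over $\lambda$ and $L$, using the first as a majorant for the second. The set $\{\lambda_t<1\}$ is harmless.

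(b) Apply the second estimate of Lemma~\ref{growth} at a point of $\gamma$ nearest to $z_w$, with $R=C(1+|\zeta|)\delta_w$.

(c) For dyadic $R$, consider the part of the domain of integration where $R/2<|z_w-\xi|\le R$. Its measure is at most $CtL^2$ by \eqref{pack}. If $w$ belongs to it, then $B(\xi,2R)\subset B(z_w,6L\delta_w)$, and hence
\[
ct=cG(z_w)\le\omega(B(\xi,2R))\le(6L)^3t\lambda_t(w).
\]
The integral is thus at most $CtL^5\sum t/\omega(B(\xi,2R))$, where the sum runs over the dyadic $R\le C$ with $\omega(B(\xi,2R))\ge ct$. By Lemma~\ref{growth}, this sum is dominated by a fixed geometric series.
\end{proof}

For an integer $j\ge5$ and a positive measure $\mu$ on $\gamma$, define
\[
k_j(z,\xi)=\frac1{G(z)}\Big(\frac{\delta(z)}{|z-\xi|}\Big)^{j+1},\qquad\K_j\mu(z)=\int k_j(z,\xi)\,d\mu(\xi).
\]
Summing (c) over dyadic $L$, we obtain
\begin{equation}\label{tail}
\int k_j(z_w,\xi)\frac{dm}{\lambda_t}\le C_j,\qquad\int_{\{|z_w-\xi|>L\delta_w\}}k_j(z_w,\xi)\frac{dm}{\lambda_t}\le\frac{C_j}L.
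\end{equation}
H\"older's inequality and (a) then give
\begin{equation}\label{third}
\int\K_j\mu(z_w)^{1/3}\,dm\le C_j\|\mu\|^{1/3}.
\end{equation}
Summing over dyadic $t$ and using the distortion property, we also get
\begin{equation}\label{maximal}
\int\sup_{0<t\le T}\big[(G\,\K_5\mu)(\psi(e^tw))\big]^{1/3}dm\le C(T\|\mu\|)^{1/3},\qquad T\le2.
\end{equation}
The last two estimates are scale invariant, so they hold for arcs of any capacity.

We need two compactness statements. First, Beurling's estimate and interior gradient bounds show that a locally bounded sequence $u_{t,w}$, with $t\to0$, is equicontinuous. Its limits are subharmonic, and where they are positive they are harmonic and the convergence is smooth. Second, the maps
\[
\Psi_{t,w}(s)=A_{t,w}^{-1}(\psi(e^{ts}w))
\]
are univalent on $\{\Re s>0,\ |\operatorname{Im}s|<\pi/t\}$, with $\Psi_{t,w}(1)=\Psi_{t,w}'(1)=1$. They therefore form a normal family. Note that $u_{t,w}(\Psi_{t,w}(s))=\Re s$. On the curve $\{u_{t,w}=1\}$, the measure $t^{-1}dm$ becomes $|\nabla u_{t,w}|\,|d\zeta|/2\pi$.

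Put $E_1=\{p=1\}$ and $E_2=\{0<p<1\}$. These sets cover almost all of $\T$. The map $\psi$ is injective on $E_1$, and $\psi(E_1)\cap\psi(E_2)=\emptyset$. Let $S$ be the set where $\psi'$ has a finite non-zero angular limit.

\begin{lem}\label{cone}
The Green function straightens on $S$, and $m(E_2\setminus S)=0$.
\end{lem}

\begin{proof}
By the theorem of Bishop, Carleson, Garnett and Jones, $\omega_+$ and $\omega_-$ are mutually singular off the set of tangent points of $\gamma$; see \cite{BCGJ} and \cite[Section~VI.6]{GM}. By McMillan's theorem, almost every point outside $S$ is mapped to a twist point \cite[Chapter~6]{Pom}. A twist point is not a tangent point, so the second claim follows.

By Egorov's theorem, it suffices to prove the first claim on a compact set $E\subset S\cap\T_\pm$ on which the angular limits are attained uniformly. Joining nearby points of $E$ through their Stolz angles gives $\psi(w')-\psi(w)=(\psi'(w)+o(1))(w'-w)$ as $w'\to w$ in $E$. At a density point $w$ of $E$, the image of $t^{-1}\psi_*(m|_E)$ under $A_{t,w}^{-1}$ therefore tends vaguely to the measure $dy/2\pi$ on the imaginary axis.

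For a.e.\ such $w$, the point $\psi(w)$ is a Lebesgue point for the density of $\psi_*(m|_E)$ with respect to $\omega$, and the value there is $p(w)$. Since $G$ has Riesz measure $\omega$, the Laplacian of $u_{t,w}$ tends to $dy/p(w)$, which is the Laplacian of $\ell_{p(w)}$. By Lemma~\ref{growth}, $u_{t,w}$ is locally bounded. Each limit differs from $\ell_{p(w)}$ by a function harmonic in $\C$. As $\Psi_{t,w}(s)\to s$, this difference vanishes in the right half-plane, and hence everywhere.
\end{proof}

\section{The upper bound}

\subsection{Extremal signatures and dual functions}
Put $P_n=T_n/\W_n$, so that $\|P_n\|_\gamma=1$. There is a probability measure $\mu_n$, supported on finitely many points of $\gamma$ where $|P_n|=1$, for which $P_n$ is orthogonal to all polynomials of lower degree \cite{RS}. With $\sigma_n=\overline{P_n}\,\mu_n$, this gives
\begin{equation}\label{cauchy}
f_n(z):=\int\frac{d\sigma_n(\xi)}{z-\xi}=\W_nz^{-n-1}+O(z^{-n-2}).
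\end{equation}
The \emph{dual functions}
\[
D_{n,j}(w)=(-n)^{-j}w^n\,(w\psi'(w))^{j+1}f_n^{(j)}(\psi(w)),\qquad D_n=D_{n,0},
\]
are holomorphic in $\Delta$, and $D_n(\infty)=\W_n$. Differentiating under the integral sign shows that
\begin{equation}\label{deriv}
|D_{n,j}(e^tw)|\le a_j\,\K_j\mu_n(z_w)\quad\text{for }t=j/n,\qquad a_j=j!\,e^jj^{-j}.
\end{equation}
Up to a constant, such a bound persists on the higher Green curves.

\begin{lem}\label{pointwise}
We have $|D_n(\phi(z))|\le C\,\K_5\mu_n(z)$ whenever $10/n\le G(z)\le1$. Consequently,
\begin{equation}\label{residual}
|f_n(z)|e^{nG(z)}\le C\int\frac{d\mu_n(\xi)}{|z-\xi|}\qquad\text{whenever }G(z)\le1.
\end{equation}
\end{lem}

\begin{proof}
We first prove the estimate for $D_{n,5}$. Let $t=5/n$ and $2t\le s=G(z_0)\le2$. Put $w_0=\phi(z_0)$, and let $\nu$ be the harmonic measure of $\{G>t\}$ at $z_0$. We apply the M\"obius map $M(z)=1/(z-z_0)$ and mark objects belonging to the arc $M(\gamma)$ with a tilde. Up to a rotation, $\tilde\phi\circ M=b\circ\phi$, where $b(w)=(\bar w_0w-1)/(w-w_0)$.

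On the circle $|w|=e^t$ we have
\[
\log|b|\le\log\frac{\sinh((s+t)/2)}{\sinh((s-t)/2)}\le\min\{Ct/s,2\}.
\]
The angular derivative of $\arg b$ on this circle is the average of the Poisson kernels with radii $e^{-(s-t)}$ and $e^{-(s+t)}$. Thus $\arg b$ increases by $2\pi$, and $d\nu\le d\arg b/\pi$.

Let $\tilde\mu=M_*(|\xi-z_0|^{-6}\mu_n)$. Since $\delta$ is comparable to the conformal radius, on $\{G=t\}$ we have $\tilde\delta(Mz)\asymp\delta(z)|z-z_0|^{-2}$, and therefore
\[
t\,\K_5\mu_n(z)\asymp|z-z_0|^6\,(\tilde G\,\tilde\K_5\tilde\mu)(Mz).
\]
Jensen's inequality and \eqref{maximal} for $M(\gamma)$ give
\[
\int\log(\tilde G\,\tilde\K_5\tilde\mu)(Mz)\,d\nu\le\log\big(Ct\|\tilde\mu\|/s\big).
\]
Also $\int\log|z-z_0|\,d\nu=\log r-(s-t)$, where $r\le C\delta(z_0)$ is the conformal radius of $\{G>t\}$ at $z_0$. Subharmonicity and \eqref{deriv} now yield
\begin{equation}\label{five}
|D_{n,5}(w_0)|\le C\delta(z_0)^6\|\tilde\mu\|/s=C\,\K_5\mu_n(z_0).
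\end{equation}

Next let $s\le1$, write $w_0=e^sw$, and put $\Xi(y)=e^y|\psi'(e^yw)|$. For $s\le y'\le y$ we have
\[
\Xi(y')/\Xi(y)\le C(y/s)^C,\qquad|D_{n,5}(e^yw)|\le C(y/s)^C\,\K_5\mu_n(z_0).
\]
For $y\le2$ this follows from \eqref{five} and the distortion property. For larger $y$ we use in addition that $\Xi(y)\asymp e^y$, that $\K_5\mu_n\asymp1$ on $\{G=2\}$, and the maximum principle. We insert these bounds in Taylor's formula $f_n(z_0)=-\frac1{24}\int_{z_0}^\infty(z-z_0)^4f_n^{(5)}(z)\,dz$, taken along the Green line, where $|dz|=\Xi(y)\,dy$. This gives
\[
|D_n(w_0)|\le C\,\K_5\mu_n(z_0)\;n^5\!\int_0^\infty e^{-nv}v^4(1+v/s)^C\,dv\le C\,\K_5\mu_n(z_0).
\]
Finally, \eqref{residual} is trivial where $G\le10/n$. Elsewhere it follows from $|f_n|e^{nG}=|D_n\circ\phi|\,G/\delta$.
\end{proof}

In particular, $(D_n)$ is a normal family. We fix a subsequence along which $\mu_n\to\mu$ weakly and $D_n\to D$ locally uniformly in $\Delta$. Our task is to estimate $D(\infty)=\lim\W_n$. Differentiating $f_n=\phi^{-n}(D_n\circ\phi)\,\phi'/\phi$ shows that $D_{n,j}\to D$ for each fixed $j$. Moreover, $|D\circ\phi|\le C\,\K_5\mu$ on $\{0<G\le1\}$, so $D$ belongs to the Hardy space $H^{1/3}(\Delta)$ by \eqref{third}.

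\subsection{Where the Green function straightens}

\begin{lem}\label{straight}
Suppose that $G$ straightens on $E$, and let $q=p$ or $q=1/2$. Then
\[
\int_Eq|D|\,dm\le\mu(\psi(E)).
\]
\end{lem}

\begin{proof}
Fix $j\ge5$ and $\lambda\ge1$, and put $t=j/n$. By Lemma~\ref{crowd}(a), there are sets $X_n\subset E\cap\{\lambda_t\le\lambda\}$ with $\limsup m(E\setminus X_n)\le C\lambda^{-1/2}$ such that $u_{t,w}-\ell_{p(w)}\to0$ on compact sets, uniformly for $w\in X_n$. We claim that
\begin{equation}\label{kernel}
\limsup_{n\to\infty}\,\sup_{\xi\in\gamma}\int_{X_n}q(w)k_j(z_w,\xi)\,dm\le b_j:=\frac1{2\pi}\int_{\mathbb R}\frac{dy}{(1+y^2)^{(j+1)/2}}.
\end{equation}

Let $\xi=\xi_n$ be any sequence in $\gamma$. By \eqref{tail}, we may fix $L$ and keep only those $w\in X_n$ with $|z_w-\xi|\le L\delta_w$. For these, $ct\le\omega(B(\xi,2L\delta_w))\le27L^3\lambda t$. By Lemma~\ref{growth}, the numbers $\delta_w$ are mutually comparable, with constants depending on $L$ and $\lambda$.

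Pick one such point $w_0$, and use the coordinate $\zeta=A_{t,w_0}^{-1}(z)$. Then $\xi$ and all the relevant $z_w$ lie in a fixed disc. Along a subsequence, $u=u_{t,w_0}$ tends to some $\ell_{p_0}$, where $p_0>0$ by Lemma~\ref{crowd}(b), and $\xi$ tends to a zero $\zeta_0$ of $\ell_{p_0}$. Up to $o(1)$, the integral in question is
\[
\frac1{2\pi}\int q\,\big(|\nabla u|\,|\zeta-\zeta_0|\big)^{-j-1}|\nabla u|\,|d\zeta|,
\]
taken over a bounded part of $\{u=1\}$.

Put $\kappa=(1-p_0)/p_0$. The curve $\{u=1\}$ converges smoothly to the line $\Re\zeta=1$ together with, if $\kappa>0$, the line $\Re\zeta=-1/\kappa$. Without the factor $q$, each line contributes at most $b_j$. At the point $\zeta$ corresponding to $z_w$ we have
\[
\frac{1-p(w)}{p(w)}+o(1)=u_{t,w}(-1)=u\Big(\zeta-\frac{2\nabla u}{|\nabla u|^2}\Big).
\]
This tends to $\kappa$ on the first line and to $1/\kappa$ on the second. So $p(w)$ tends to $p_0$ and to $1-p_0$, respectively. For either choice of $q$ the two weights add up to $1$, which proves \eqref{kernel}.

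For continuous $h\ge0$ on $\gamma$, the estimates \eqref{deriv}, \eqref{kernel} and \eqref{tail} give
\[
\limsup_{n\to\infty}\int_{X_n}h(\psi)\,q\,|D_{n,j}(e^tw)|\,dm\le a_jb_j\int h\,d\mu.
\]
The functions $v_n(w)=|D_{n,j}(e^tw)|^{1/4}$ are bounded in $L^{4/3}$ by \eqref{third}. Let $v$ be a weak limit of $v_n$, and let $v_\lambda$ be a weak limit of $v_n1_{X_n}$ along a further subsequence. By subharmonicity, $|D|^{1/4}$ is majorized by the Poisson integral of $v$, so $|D|\le v^4$ a.e.\ on $\T$. By convexity, $\int h(\psi)qv_\lambda^4\,dm\le a_jb_j\int h\,d\mu$. By H\"older's inequality, $\|v1_E-v_\lambda\|_1\le C_j\lambda^{-1/8}$. Letting $\lambda\to\infty$, Fatou's lemma gives
\[
\int_Eh(\psi)\,q|D|\,dm\le a_jb_j\int h\,d\mu.
\]
Since $a_j\sim\sqrt{2\pi j}$ and $b_j\sim1/\sqrt{2\pi j}$, we conclude that $\psi_*(q|D|1_Em)\le\mu$.
\end{proof}

\begin{lem}\label{H1}
The function $D$ belongs to $H^1(\Delta)$.
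\end{lem}

\begin{proof}
By Smirnov's theorem it suffices to show that $D\in L^1(\T)$. On $E_2$, this follows from Lemmas~\ref{cone} and~\ref{straight} with $q=1/2$. To treat $E_1$, note that for every $\varepsilon>0$,
\[
|D(e^tw)|^{1/3}\le C\varepsilon^{-2}\,\K_5\mu(z_w)/\lambda_t(w)+\varepsilon\lambda_t(w)^{1/2}.
\]
We integrate against $h(\psi)$ and let $t\to0$. By \eqref{tail} and Lemma~\ref{crowd}(a), this gives $\psi_*(|D|^{1/3}m)\le C(\varepsilon^{-2}\mu+\varepsilon\omega)$. Comparing densities with respect to $\omega$ and optimizing over rational $\varepsilon$, we find that $|D|\le C\frac{d\mu}{d\omega}\circ\psi$ a.e.\ on $E_1$. The right-hand side is integrable.
\end{proof}

\subsection{Transplanting Chebyshev polynomials}
The signature can be tested against functions that are only defined near a subarc. Let $J\subset\gamma$ be an open subarc containing neither endpoint of $\gamma$. Then
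\[
V_J=\{\psi(rw):w\in\psi^{-1}(J),\ 1\le r<2\}
\]
is an open topological rectangle, which $J$ cuts into two halves.

\begin{lem}\label{pairing}
Let $Q_n$ be holomorphic on $V_J$, with $|Q_n|\le1$ on $J$ and $|Q_n|\le2e^{nG}$ on $V_J$. Suppose that $Q_n/\phi^n\to g\circ\phi$ pointwise on $V_J\setminus J$. If $g\circ\phi$ vanishes on one half of $V_J$, or if $p=1$ a.e.\ on $\psi^{-1}(J)$, then
\[
\int_{\psi^{-1}(J)}|gD|\,dm\le\mu(J).
\]
\end{lem}

\begin{proof}
By \eqref{residual}, $Q_nf_n$ is bounded in $L^{3/2}(V_J)$ with respect to area. On $V_J\setminus J$ it converges pointwise to $\Phi=((gD)\circ\phi)\,\phi'/\phi$.

The arc itself may have positive area, and we set $\Phi=0$ there. Polynomials are dense in $C(\gamma)$ by Lavrentiev's theorem, so $\sigma_n\to0$ weakly. The Cauchy transform is compact from measures on $\gamma$ to $L^1_{\rm loc}$, so $f_n\to0$ in $L^1_{\rm loc}$. Altogether, $Q_nf_n\to\Phi$ in $L^1(V_J)$.

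Since $\bar\partial(Q_nf_n)=\pi Q_n\sigma_n$, we get $|\frac1\pi\int\Phi\,\bar\partial\chi\,dA|\le\int|\chi|\,d\mu$ for $\chi\in C_c^\infty(V_J)$. Stokes' formula on $\{G>t\}$ and Lemma~\ref{H1} give
\[
-\frac1\pi\int\Phi\,\bar\partial\chi\,dA=\lim_{t\to0}\int\chi(\psi(e^tw))(gD)(e^tw)\,dm=\int\chi(\psi)\,gD\,dm.
\]
Hence $|\psi_*(gD\,m)|\le\mu$ on $J$. Under either hypothesis, $\psi$ is injective on a set carrying $gD\,m$, so no cancellation occurs.
\end{proof}

The next lemma uses that $\Lambda$ is finite. This is proved independently in Section~\ref{s:const}.

\begin{lem}\label{rough}
For every Borel set $X\subset E_1$, we have $\int_X|D|\,dm\le\Lambda\,\mu(\psi(X))$.
\end{lem}

\begin{proof}
Let $I\subset\T_+$ be an open arc with $m(I)=1/N$, where $N$ is an integer. Put $J=\psi(I)$ and $\epsilon=e^{2\pi i/N}$. Attach $N$ copies of $V_J$ to $\Delta$, identifying $\psi(rw)$ in the $l$th copy with $\epsilon^lrw$, for $w\in I$ and $1<r<2$. The resulting Riemann surface is homeomorphic to the domain
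\[
\Delta\cup\bigcup_l\{\epsilon^lrw:w\in I,\ r>1/2\},
\]
as one sees by sending $\psi(rw^*)$ in the $l$th copy to $\epsilon^lw/r$. By Koebe's uniformization theorem for planar surfaces, it has a conformal embedding $\iota$ into $\widehat\C$ with $\iota(w)=w+O(1)$ at infinity. Then $K=\widehat\C\setminus\iota(\Delta)$ is a continuum of capacity $1$.

Let $P_n^K$ be the Chebyshev polynomials of $K$, normalized to have norm $1$. Along a subsequence, $P_n^K(\iota(w))/w^n\to g(w)$ in $\Delta$, with $|g|\le1$ and $g(\infty)\ge1/\Lambda$. For some $l$, therefore,
\[
N\int_I\log|g(\epsilon^lw)|\,dm\ge-\log\Lambda.
\]
Let $Q_n=\epsilon^{-ln}P_n^K\circ\iota$ on the $l$th copy of $V_J$. The map $\iota$ sends $J$ and the unattached half into $K$, so $|Q_n|\le1$ there. Lemma~\ref{pairing} gives $\int_I|g(\epsilon^lw)D(w)|\,dm\le\mu(J)$. By Jensen's inequality,
\[
\exp\Big(\frac1{m(I)}\int_I\log|D|\,dm\Big)\le\Lambda\,\frac{\mu(\psi(I))}{m(I)}.
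\]
We shrink $I$ to a point. It follows that a.e.\ on $\T_+$, the function $|D|$ is at most $\Lambda$ times the density of the pull-back of $\mu$. The same holds on $\T_-$. The lemma follows since $\psi$ is injective on $E_1$.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{bounds}]
Choose a set $E$ of measure $1-\tau$ on which $G$ straightens. By Lemma~\ref{cone}, we may assume that $E_2\subset E\subset E_1\cup E_2$. Put $X=E_1\setminus E$, so that $\psi(X)\cap\psi(E)=\emptyset$. Let $q=p$ on $E$ and $q=1/\Lambda=p/\Lambda$ on $X$. Lemmas~\ref{straight} and~\ref{rough} give $\int q|D|\,dm\le1$. Hence
\[
\log D(\infty)\le\int\log|D|\,dm\le-\int\log q\,dm=\tau\log\Lambda-\log\rho(\infty).\qedhere
\]
\end{proof}

\section{The lower bound}

The functions $g_n(w)=P_n(\psi(w))/w^n$ lie in the unit ball of $H^\infty(\Delta)$, and $g_n(\infty)=1/\W_n$. Let $g$ be a weak-$*$ limit of a subsequence.

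\begin{lem}\label{visser}
For a.e.\ $w\in E_2$, we have $|g(w)|+|g(w^*)|\le1$.
\end{lem}

\begin{proof}
Put $\vartheta(w)=w^*/w$. The map $w\mapsto w^*$ reverses orientation, so $\arg\vartheta(e^{i\theta})$ has a finite derivative $a(\theta)\le-1$ for a.e.\ $\theta$. We first show that
\begin{equation}\label{osc}
g_n\vartheta^{nk}\to0\quad\text{weak-$*$ on $\T$, for each }k\ge1.
\end{equation}
Let $\chi$ be a Schwartz function with integral $1$ and Fourier transform supported in $(-\frac12,\frac12)$. The spectrum of $g_n$ is non-positive, so
\[
\int g_n(e^{i(\theta+y/n)})\,e^{ika(\theta)y}\chi(y)\,dy=0.
\]
At each point of differentiability, it follows by dominated convergence that the average $\int(g_n\vartheta^{nk})(e^{i(\theta+y/n)})\chi(y)\,dy$ tends to zero. These averages are uniformly bounded, and they differ from $g_n\vartheta^{nk}$ by a weak-$*$ null sequence. This proves \eqref{osc}. Replacing $g_n$ by $1$ and taking conjugates, we also get $\vartheta^{nk}\to0$ for all $k\ne0$.

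The involution $w\mapsto w^*$ preserves $E_2$ and its null sets, so it preserves weak-$*$ convergence on $E_2$. Since $g_n(w^*)=g_n(w)\vartheta(w)^{-n}$, we find that on $E_2$ the sequence $g_n\vartheta^{nk}$ tends to $g(w^*)$ for $k=-1$, and to $0$ for $k\le-2$.

Let $\mathcal F_N\ge0$ be the Fej\'er kernel on $\T$, and let $|c|=1$. Taking weak limits in $|g_n\mathcal F_N(c\vartheta^n)|\le\mathcal F_N(c\vartheta^n)$ gives $|g(w)+(1-1/N)\bar c\,g(w^*)|\le1$ a.e.\ on $E_2$. Now let $N\to\infty$, and let $c$ run through a countable dense set.
\end{proof}

The next step is the argument of \cite[Section~3]{BERW}, written without arc length. It proves the lower bound in \eqref{bounds}.

\begin{prop}\label{lower}
We have $g(\infty)\le\rho(\infty)$, with equality only if $g=\rho$.
\end{prop}

\begin{proof}
By the definition of $p$ and Lemma~\ref{visser},
\[
\int\frac{|g|}p\,dm=\int_\gamma\;\sum_{\psi(w)=z,\ p(w)>0}|g(w)|\;d\omega(z)\le1.
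\]
As $\rho$ is outer, $g/\rho$ lies in the unit ball of $H^1(\Delta)$. Its value at infinity is at most $1$, with equality only for the constant function.
\end{proof}

\section{Szeg\H{o}--Widom asymptotics and rigidity}

\begin{proof}[End of the proof of Theorem~\ref{main}]
If $\tau=0$, then \eqref{CSZ} follows from \eqref{bounds}. Conversely, assume \eqref{CSZ}. Proposition~\ref{lower} shows that $g_n\to\rho$ weak-$*$, which gives \eqref{SW}. By Lemma~\ref{cone}, it remains to prove that $G$ straightens on $E_1$.

Let $t$ run through a sequence tending to zero. We are free to thin out this sequence. Call $(u,\Psi)$ a \emph{blow-up at $w$} if it is a limit of $(u_{t,w},\Psi_{t,w})$ along a subsequence, which may depend on $w$, on which $\lambda_t(w)$ is bounded. We shall show that for a.e.\ $w\in E_1$ every blow-up has $u=\ell_1$. By Lemma~\ref{crowd}(b) and compactness, this implies that
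\[
1_{\{\lambda_t\le\lambda\}}(w)\max_{|\zeta|\le R}|u_{t,w}-\ell_1|\to0\quad\text{a.e.\ on }E_1
\]
for all $\lambda$ and $R$. Convergence in measure then follows from Lemma~\ref{crowd}(a).

\smallskip\noindent\emph{Step 1: $\Psi$ inverts a polynomial.}
For $k\ge1$, put $n_k=\lfloor1/(kt)\rfloor$. The functions $g_{n_k}(e^tw)$ are bounded by $1$ and tend weak-$*$ to $\rho$. Since $|\rho|=1$ on $E_1$, they converge in $L^2(E_1)$. After thinning, they converge a.e.\ on $E_1$ for every $k$. At such a point $w$, the maximum principle gives $g_{n_k}(e^{ts}w)\to\rho(w)$ for all $s$ with $\Re s>0$.

Let $(u,\Psi)$ be a blow-up at $w$. The polynomials $\overline{\rho(w)}\,w^{-n_k}P_{n_k}\circ A_{t,w}$ are bounded by $\exp(u_{t,w}/k)$. They therefore have entire limits $\Theta_k$ with
\[
|\Theta_k|\le e^{u/k},\qquad\Theta_k(\Psi(s))=e^{s/k}.
\]
Thus $\Theta_1=\Theta_k^k$ for all $k$, so $\Theta_1$ has no zeros. Write $\Theta_1=e^h$ with $h(\Psi(s))=s$. By Lemma~\ref{crowd}(b), $\Re h\le u=O(1+|\zeta|^3)$. Hence $h$ is a polynomial of degree at most three.

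\smallskip\noindent\emph{Step 2: $\Psi$ is the identity.}
The map $\Psi$ is univalent in the right half-plane. It also continues univalently to each disc about $1+iy$ that avoids the critical values of $h$, of which there are at most two. Bieberbach's inequality therefore gives
\[
\int_{\mathbb R}|(\Psi''/\Psi')(1+iy)|^2\,dy\le C.
\]
Put $\beta_t(w)=|\Psi_{t,w}''(1)|\le4$, and note that $|(\Psi_{t,w}''/\Psi_{t,w}')(1+iy)|=\beta_t(e^{ity}w)$. We apply the reverse Fatou lemma on $\{\lambda_t\le\lambda\}$ and let $\lambda\to\infty$, using Lemma~\ref{crowd}(a). For every $Y>0$ this gives
\[
\limsup_{t\to0}\int_{E_1}\frac1Y\int_0^Y\beta_t(e^{ity}w)^2\,dy\,dm\le\frac CY.
\]
Rotations act continuously on $L^1(\T)$, so the left-hand side equals $\limsup\int_{E_1}\beta_t^2\,dm$, whatever the value of $Y$. It is therefore zero. After thinning, $\int_0^1\beta_t(e^{ity}w)^2dy\to0$ a.e.\ on $E_1$. At such points every blow-up has $\Psi''=0$. Hence $\Psi(s)=s$, $\Theta_1(\zeta)=e^\zeta$, and $u=\Re\zeta$ on the closed right half-plane.

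\smallskip\noindent\emph{Step 3: $u$ vanishes on the left half-plane.}
Let $Z_t=\{w':|g_{n_1}(e^tw')|\le1/2\}$. By Step~1, $m(Z_t\cap E_1)\to0$. We claim that, for each $L\ge1$,
\[
N_{t,L}(w):=t^{-1}m\{w'\in Z_t:|z_{w'}-z_w|\le L\delta_w\}\to0\quad\text{in measure on }E_1.
\]
Take compact sets $X_1\subset E_1$ and $X_2\subset E_2$. Their images under $\psi$ are disjoint. So for small $t$ and $w\in X_1$, no point $w'\in X_2$ is counted in $N_{t,L}(w)$. If $w'$ is counted and $\xi\in\gamma$ is nearest to $z_{w'}$, then $|z_w-\xi|\le CL\delta_w$. Fubini's theorem and Lemma~\ref{crowd}(c) give
\[
\int_{X_1\cap\{\lambda_t\le\lambda\}}N_{t,L}\,dm\le C\lambda L^5m(Z_t\setminus X_2)\le C\lambda L^5m(E_2\setminus X_2)+o(1).
\]
The claim follows by letting $X_2$ exhaust $E_2$, and then letting $X_1$ exhaust $E_1$ and $\lambda\to\infty$. After thinning, $N_{t,L}\to0$ a.e.\ on $E_1$ for all $L$.

Suppose that a blow-up at such a point does not vanish on the left half-plane. It is subharmonic and vanishes on the imaginary axis, so it is unbounded in that half-plane. Thus $\{u=1\}$ contains an arc in $\{\Re\zeta<0\}$ on which $\nabla u\ne0$. The nearby arcs of $\{u_{t,w}=1\}$ correspond to sets of $w'$ of measure comparable to $t$. On these sets,
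\[
|g_{n_1}(e^tw')|=|P_{n_1}(z_{w'})|e^{-n_1t}=e^{\Re\zeta-1}+o(1)<1/2.
\]
This contradicts $N_{t,L}(w)\to0$ for large $L$. Hence $u=\ell_1$.
\end{proof}

\section{Sharpness}

\subsection{The constant $\Lambda$}\label{s:const}

\begin{proof}[Proof of Theorem~\ref{const}]
Let $K$ be a continuum of capacity $1$, with exterior domain $\Omega$ and Green function $G$. Formula \eqref{cauchy} holds for $K$ as well. The differential $f_n\,dz$ has only simple poles, and the moduli of its residues add up to $1$. By Lemma~\ref{area}, a ball of radius $r$ in the metric $|f_n||dz|$ has area at most $4\pi r$.

On $\Omega$, consider the primitive $F(z)=\int_\infty^zf_n=-\W_nz^{-n}/n+\cdots$. For each $\theta\in[0,2\pi n)$, a ray on which $F=re^{i\theta}$ issues from infinity. Let $s(\theta)\le\infty$ be the value of $r$ at which it first leaves $\Omega$. We discard the finitely many rays that run into a zero of $f_n$. The others are disjoint, since $F$ is single-valued and locally injective along them. Therefore
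\begin{equation}\label{rays}
\frac12\int_0^{2\pi n}\min\{s(\theta),r\}^2\,d\theta\le4\pi r,\qquad r>0.
\end{equation}

Next we use the length--area argument behind radial symmetrization; cf.\ \cite{Mar}. Let $M$ be the minimum of $nG$ on the small curve $|F|=\varepsilon$ around infinity, so that $M=\log(\W_n/(n\varepsilon))+o(1)$ as $\varepsilon\to0$. The function $\min\{nG,M\}$ has Dirichlet integral $2\pi nM$. On almost every ray it passes from $M$ to $0$ between $r=\varepsilon$ and $r=s(\theta)$. The Cauchy--Schwarz inequality in the variable $\log r$ gives
\[
2\pi nM\ge\int_0^{2\pi n}\frac{M^2\,d\theta}{\log(s/\varepsilon)}\ge\int_0^{2\pi n}\big(2M-\log(s/\varepsilon)\big)\,d\theta.
\]
Put $x=ns/4$, and write $\langle\cdot\rangle$ for the mean over $\theta$. Letting $\varepsilon\to0$, we obtain $\log(\W_n/4)\le\langle\log x\rangle$. Estimate \eqref{rays} reads $\langle\min\{x,r\}^2\rangle\le r$. For all $x>0$,
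\[
\log x\le-\frac12+\int_1^\infty\min\{x,r\}^2\,\frac{dr}{r^3}.
\]
Hence $\langle\log x\rangle\le1/2$, that is, $\W_n\le4\sqrt e$.

For the lower bound, consider the Schwarz--Christoffel map
\[
\psi(w)=w\Big[\big(1+w^{-1}\big)\big(1-\tfrac74w^{-1}+w^{-2}\big)\Big]^{2/3}.
\]
It takes $\Delta$ onto the complement of a set $Y$ of capacity $1$, made of three segments meeting at the origin at equal angles. Since $|\psi(e^{i\theta})|^3=8(1+\cos\theta)(\cos\theta-\frac78)^2$, the tips are $b=4^{-1/3}$ and $ae^{\pm2\pi i/3}$, where $a=\frac54\,4^{1/3}$.

The set $K=\{z:z^k+b\in Y\}$ is a continuum of capacity $1$. By symmetry and uniqueness, its Chebyshev polynomial of degree $2k-1$ has the form $z^{k-1}(z^k-c)$. The two long tips are at distance $\sqrt3\,a$ from each other, and at distance $\sqrt{a^2+ab+b^2}$ from $b$. Evaluating at their preimages and letting $k\to\infty$ gives
\[
\Lambda\ge\tfrac{\sqrt3}2\,a\sqrt{a^2+ab+b^2}=4.0607\ldots\qedhere
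\]
\end{proof}

\subsection{Generic arcs}
For fixed $n$, the Widom factor is continuous on continua in the Hausdorff metric. Indeed, by Beurling's estimate, each of two nearby continua lies in the set $\{G\le\varepsilon\}$ of the other. Their capacities then differ by at most a factor $e^\varepsilon$, and their Chebyshev norms by at most a factor $e^{n\varepsilon}$.

\begin{proof}[Proof of the second part of Theorem~\ref{sharp}]
The injective maps form a $G_\delta$ subset of $C([0,1],\C)$, and hence a Baire space. Polygonal arcs are dense in it. Fix $a\in(1,\Lambda)$ and $N\ge1$. The arcs for which $|\W_n-a|<1/N$ for some $n\ge N$ form an open set, and we show that it is dense. Baire's theorem then makes every point of $[1,\Lambda]$ a limit point for a generic arc, and \eqref{bounds} forces $\rho\equiv1$ and $\tau=1$.

Choose a continuum and a degree $k$ with $\W_k>a$. The $k$th Widom factors of its sublevel sets $\{G\le s\}$ vary continuously and tend to $1$ as $s\to\infty$. So there is a closed analytic Jordan domain $K_0$ with $\W_k(K_0)=a$. We may assume that $0$ is an interior point. The conformal radii from $0$ foliate $K_0\setminus\{0\}$, and the argument has uniformly bounded oscillation along them.

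Let $\gamma$ be a polygonal arc with Faber polynomials $F_d$, and put $Q=e^{-2\eta d}F_d$ for a small $\eta>0$. As $d\to\infty$, we have $F_d\sim\phi^d$ and $F_d'\sim(\phi^d)'$ uniformly on $\{G\ge\eta\}$. For large $d$, the set $K=Q^{-1}(K_0)$ therefore lies between $\{G\le\eta\}$ and $\{G\le3\eta\}$, and neither $Q$ nor $Q'$ vanishes on $\{G\ge\eta\}$. Averaging over the fibres of $Q$ shows that $T_{kd}^K$ is a multiple of $T_k^{K_0}\circ Q$; see \cite{KB}. Thus $\W_{kd}(K)=a$.

We join each $z\in K$ to $\gamma$ within $K$. If $G(z)>\eta$, we first lift the conformal radius from $q=Q(z)$ towards $0$ until the lift reaches $\{G=\eta\}$. Along the lift, $\arg\phi$ changes by $O(1/d)$. We then follow the Green line to $\gamma$. These paths have uniformly small diameter when $\eta$ is small and $d$ is large.

Take a finite set that is very dense in $K$. After a slight displacement of its points, their paths are disjoint. At the foot of each path, replace a tiny piece of $\gamma$ by a narrow detour that runs along the path and back. The new Jordan arc is uniformly close to $\gamma$, and it is as close to $K$ in the Hausdorff metric as we wish. Its Widom factor of degree $kd$ is therefore within $1/N$ of $a$.
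\end{proof}

\subsection{Arcs with prescribed $\tau$}

\begin{proof}[Proof of the first part of Theorem~\ref{sharp}]
A segment settles $\alpha=0$, and a generic arc settles $\alpha=1$. Let $0<\alpha<1$. Take an arc $\gamma$ with $p=1$ a.e.\ and limit set $[1,\Lambda]$, rotated so that $\psi(-1)$ is an endpoint. We shall prolong it by an analytic arc.

Attach $U=\C\setminus\psi((-\infty,-1])$ to $\Delta$ by identifying $\psi(w)$ with $w^\alpha$, for $|w|>1$ and $|\arg w|<\pi$. Put $I=\{w\in\T:|\arg w|<\pi\alpha\}$. Sew $\T\setminus\overline I$ to itself by $w\sim\bar w$, using the local coordinate $w+1/w$. The resulting Riemann surface is a topological sphere with one point removed.

In the coordinate $\log w$, its end arises from a punctured neighbourhood of $\psi(-1)$ by inserting a sector of angle $\pi$ along the Green line. Stretching a sector of angle $\pi/2$ about that line to the angle $3\pi/2$ gives a quasiconformal equivalence between the two. So the end is a puncture, and filling it in gives the Riemann sphere.

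We obtain a Jordan arc $\tilde\gamma$ of capacity $1$, with exterior map $\tilde\psi$, and a conformal map $\iota:U\to\C$ with $\iota(\psi(w))=\tilde\psi(w^\alpha)$. We have $\tilde p=1$ a.e.\ on $I$. Off $\overline I$ the arc is analytic and $\tilde p=1/2$. Hence $1/\tilde\rho(\infty)=2^{1-\alpha}$ and $\tau(\tilde\gamma)\le\alpha$.

Given $W\in[1,\Lambda]$, choose a subsequence with $\W_n(\gamma)\to W$, and put $\tilde n=\lfloor n/\alpha\rfloor$. We may assume that $\alpha\tilde n-n$ converges, that $\W_{\tilde n}(\tilde\gamma)\to\tilde W$, and that the limits $g,D,\mu$ and $\tilde g,\tilde D,\tilde\mu$ exist for the two arcs.

Lemma~\ref{pairing}, applied on $\gamma$ to $\tilde P_{\tilde n}\circ\iota$, gives $\int|\tilde g(w^\alpha)D(w)|\,dm\le1$. Since $D(\infty)=W$, Jensen's inequality yields $\int_I\log|\tilde g|\,dm\le-\alpha\log W$. Off $I$, Lemma~\ref{visser} gives $|\tilde g(w)\tilde g(\bar w)|\le1/4$. Therefore
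\[
\tilde W=1/\tilde g(\infty)\ge2^{1-\alpha}W^\alpha.
\]

For the reverse inequality, let $q(w)=|g(w^{1/\alpha})|$ on $I$ and $q=1/2$ elsewhere. We apply Lemma~\ref{pairing} on $\tilde\gamma$ to $P_n\circ\iota^{-1}$, and Lemma~\ref{straight} to $\T\setminus\overline I$. Together they give $\int q|\tilde D|\,dm\le1$. Since $g(\infty)=1/W$,
\[
\log\tilde W\le-\int\log q\,dm\le\alpha\log W+(1-\alpha)\log2.
\]
Thus every point of $[2^{1-\alpha},2^{1-\alpha}\Lambda^\alpha]$ is a limit point of $\W_n(\tilde\gamma)$. By \eqref{bounds} there are no others, and $\tau(\tilde\gamma)=\alpha$.
\end{proof}

\appendix
\section{A geometric lemma}

We use two standard facts.

First, on each stratum of meromorphic differentials, the periods over a basis of the homology of the complement of the poles, relative to the zeros and marked points, are local coordinates; see for instance \cite{CGPT}.

Second, in a compact flat disc with piecewise smooth boundary of length $L$, the points within distance $r$ of the boundary have total area at most $Lr$. This is the classical estimate for interior parallels: each component of $\{\operatorname{dist}>s\}$ is a disc, so by the Gauss--Bonnet formula the parallel curves have length at most $L$. See \cite{Har} and \cite[Chapter~1]{BZ}.

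The surgery below is known as a Schiffer variation; see \cite{ACD}.

\begin{lem}\label{area}
Let $\eta\ne0$ be a meromorphic differential on $\widehat\C$ whose poles are simple, with residues $c_1,\dots,c_N$. Put $L=2\pi\sum|c_k|$. In the metric $|\eta|$, every open ball of radius $r$ has area at most $2Lr$.
\end{lem}

\begin{proof}
If $N=2$, the surface is a cylinder of circumference $L/2$ and the claim is clear. Let $N\ge3$, and let $o$ be the centre of the ball. The area of an open ball is lower semicontinuous under perturbation of the poles and residues. We may thus assume that the zeros $q_i$ of $\eta$ are simple and different from $o$. Using period coordinates, we may also assume:

\smallskip
\noindent$(*)$ Two integer combinations of the numbers $2\pi ic_1,\dots,2\pi ic_{N-1}$ and $\int_o^{q_i}\eta$ are linearly independent over $\mathbb R$ whenever their coefficient vectors are.
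\smallskip

We now merge the zeros into $o$, one at a time, without increasing any distance from $o$. Let $q\ne o$ be a zero nearest to $o$, at distance $\ell$. A shortest path $I_1$ from $q$ to $o$ is a straight segment. The cone angle at $q$ is $4\pi$, so a second straight segment $I_2$ leaves $q$ with the same value of $\arg\eta$. We follow it for length $\ell$.

By $(*)$, the segment $I_2$ meets no zero other than $o$ after its start. It cannot reach $o$ before length $\ell$. Nor can it end at $o$. For then $I_1\cup I_2$ would be a Jordan curve with period zero, so by $(*)$ one of its sides would contain no pole. On that side $\int\eta$ would be holomorphic with boundary values on a line, which is impossible. Hence $I_1\cup I_2$ is a simple arc.

Slit the sphere along this arc. Glue the left bank of $I_1$ to the right bank of $I_2$, and vice versa, matching points at equal arc length from $q$. The result is again a sphere carrying a differential with the same residues. The zero $q$ has become two regular points, and the end of $I_2$ has merged with $o$. The other relative periods are unchanged modulo $\sum2\pi ic_k\mathbb Z$, so $(*)$ persists.

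A point of the slit at arc length $s$ from $q$ had distance at least $\ell-s$ from $o$. Both of its copies now have distance at most $\ell-s$. For any other point, we follow an old shortest path from its last visit to the slit. So no distance from $o$ has increased, and the area of the ball has not decreased.

We may therefore assume that $o$ is the only zero. The $k$th pole lies in a maximal half-infinite cylinder $\mathcal C_k$ of circumference $2\pi|c_k|$, bounded by parallel straight loops at $o$. The period of such a loop is $\pm2\pi i$ times a sum of distinct residues, so by $(*)$ it equals $\pm2\pi ic_k$. Hence the boundary is a single loop.

The cylinders have different directions, again by $(*)$. Closed geodesics with different directions cannot meet on a sphere, since all their crossings would have the same sign. So the closures of the $\mathcal C_k$ are discs meeting only at $o$. Their complement is a flat disc with perimeter $L$.

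The ball meets the cylinders in area at most $\sum2\pi|c_k|r=Lr$. It meets the flat disc in area at most $Lr$, by the estimate for interior parallels.
\end{proof}

\end{document}
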